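\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\M{{\cal M}}
\def\P{{\cal P}}
\def\X{{\cal X}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sign}
\newcommand{\pf}{\noindent{\bf Proof:}\par}
\newcommand{\fin}{$\square$\medskip}

\begin{document}
\title{Relative invariants of real rational surfaces\\ along a smooth anticanonical curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}

Let $X$ be a real rational surface and $B\subset\R X$ a disk bounded by an oval of a smooth real anticanonical curve $D$. We count the real rational curves whose real branch stays in $B$ and touches its boundary at $r\geq 2$ given points, and whose other intersections with $D$ are given too. With a sign and a weight recording the enclosed area, this count does not depend on the points, and it needs no correction by singular curves. It equals $(q^{1/2}-q^{-1/2})^{r-2}$ times a function of $q$ whose value at $q=1$ is a complex Gromov--Witten invariant of $X$. In particular, Kontsevich's number $N_d$ is a signed count of real rational curves of degree $2d$ inscribed in the oval of a cubic. We deduce existence results and lower bounds for real curves with any number of tangencies.

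\section{Statement of the results}

Let $X$ be a smooth complex projective rational surface with a real structure. Let $D\subset X$ be a smooth real anticanonical curve, so that $D$ has genus one. We make two assumptions.

(H1) $\R D$ has two components. One of them, $L$, bounds a smooth closed disk $B\subset \R X$ with $B\cap D=L$.

(H2) No rational curve of $X$ is disjoint from $D$.

The second one holds on every del Pezzo surface. Both hold for a plane cubic with an oval $L$. They still hold after blowing up a very general real set of points of $D\setminus L$, of any size, because ${\rm Pic}(X)\to{\rm Pic}(D)$ is then injective.

\subsection{Definitions}

We identify $D$ with $\C/(\ell\Z+2\pi i\Z)$, $\ell>0$, through a coordinate $\zeta=x+i\theta$ in which the real structure is $\zeta\mapsto\overline\zeta$ and $L=\{\theta=0\}$. Let $\Omega$ be the real meromorphic $2$-form with a simple pole along $D$ and residue $d\zeta$. Locally,
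$$\Omega=h\,d\zeta\wedge \frac{dg}{g},\qquad h|_D=1,$$
where $g$ is an equation of $D$ and $\zeta$ is extended holomorphically. Near $L$, we take these functions real, with $g\geq0$ on $B$. The form $\Omega$ orients $B$, and $dx$ orients $L$ as its boundary.

Let $\beta\in H_2(X;\Z)=H_2(X,B;\Z)$ be such that $n=c_1(X)\beta\geq3$. Denote by $\zeta(\beta)\in D$ the sum of the points of a divisor of ${\cal O}_X(\beta)|_D$. Let $I\subset\{1,\dots,n\}$, $r=\#I$ and $s=n-r$. Denote by $\mathbb H$ the upper half plane.

An {\it inscribed curve of class $\beta$ and type $I$} is a real morphism $u:\C P^1\to X$, with distinct marked points $z_j\in\R P^1$ for $j\in I$ and $z_j\in\mathbb H$ for $j\notin I$, such that
$$u(\R P^1)\subset B,\qquad u_*[\overline{\mathbb H}]=\beta,\qquad u^*D=\sum_{j=1}^n(z_j+\overline z_j).$$
Here $\overline{\mathbb H}$ is the closed half sphere, and $u$ is taken up to the action of $PSL_2(\R)$. Its real branch is thus oriented and has $r$ contacts of order two with $L$. We denote by $\M_I$ the space of these curves and set $\ev(u)=(u(z_1),\dots,u(z_n))$.

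Write $u(z_j)=\zeta_j=x_j+i\theta_j$. By Abel's theorem, $2\sum x_j=2\re\zeta(\beta)$ in $\R/\ell\Z$. We therefore set
$$\X=\Big\{\underline x\in(\R/\ell\Z)^n\ \Big|\ \text{the $x_j$ are distinct and }\sum x_j=\re\zeta(\beta)\Big\},$$
$$\P_I=\{\underline\zeta\in D^n\mid \underline x\in\X\text{ and }\theta_j=0\text{ for }j\in I\}.$$
Let $\P_I^*\subset\P_I$ be the subset where $\theta_j\in\,]0,2\pi[$ for every $j\notin I$. A point is called generic when it avoids some closed nowhere dense semialgebraic subset, which the proofs will specify.

Let $r\geq1$ and let $\underline\zeta\in\P_I^*$ be generic. We will see that $\ev^{-1}(\underline\zeta)$ is a finite set of immersions. For such a curve $u$, let $w(u)$ be the Whitney index of $u|_{\R P^1}$ in $B$. For $j\in I$, set $\epsilon_j(u)=+1$ if the orientations of $u(\R P^1)$ and $L$ agree at $\zeta_j$, and $\epsilon_j(u)=-1$ otherwise. The {\it sign} of $u$ is
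$$\sigma(u)=(-1)^{w(u)-1}\prod_{j\in I}\epsilon_j(u).$$
Let $\ind_u(b)$ be the winding number of $u|_{\R P^1}$ around $b\in B$. The {\it area} and the {\it quantum index} of $u$ are
$${\cal A}(u)=\int_B\ind_u\,\Omega,\qquad \kappa(u)=\frac{{\cal A}(u)}{4\pi^2}+\sum_{j\notin I}\frac{\theta_j-\pi}{2\pi}.$$
The integral converges, since near $L$ the function $\ind_u$ is supported in regions $|x-x_j|\leq C\sqrt g$.

\subsection{Statement of the results}

We set
$$\Gamma_I(\underline\zeta)=\sum_{u\in\ev^{-1}(\underline\zeta)}\sigma(u)\,q^{\kappa(u)}.$$
It belongs to the integral domain $\Z[q^\R]$ of finite integer combinations of real powers of $q$.

\begin{theo}\label{theoinv}
Assume {\rm (H1)}, {\rm (H2)}, $c_1(X)\beta\geq3$ and $r\geq2$. Then $\Gamma_I(\underline\zeta)$ is independent of the generic point $\underline\zeta\in\P_I^*$, and it depends on $I$ only through $r$.
\end{theo}

We denote it by $\Gamma^\beta_r(q)$. Let $GW_\beta$ be the genus zero Gromov--Witten invariant of $X$ in the class $\beta$, with $n-1$ point conditions.

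\begin{theo}\label{theorel}
Under the same hypotheses,
$$\Gamma^\beta_r(q)=(q^{1/2}-q^{-1/2})^{r-2}\,\Gamma^\beta_2(q)\qquad\text{and}\qquad \Gamma^\beta_2(1)=GW_\beta.$$
\end{theo}

No reality condition is imposed on $\beta$. Hence, on a blow-up of the plane at any number of points, every invariant $GW_\beta$ with $c_1(X)\beta\geq3$ is a signed count of real curves. Also, a non-zero element of $\Z[q^\R]$ vanishing to order $r-2$ at $q=1$ has at least $r-1$ terms. This gives the following.

\begin{cor}\label{corexist}
If $GW_\beta\neq0$ and $2\leq r\leq n$, then at least $r-1$ inscribed curves of class $\beta$, with distinct areas, pass through any generic $\underline\zeta\in\P^*_I$. If $r=2$, there are at least $GW_\beta$ inscribed curves. $\square$
\end{cor}

Welschinger \cite{W2} extended his invariants \cite{W1} to curves having one free tangency with an arbitrary curve $L=\partial B$, see also \cite{LP}. His count involves three kinds of correction terms. He expected their number to grow exponentially with the number of tangencies, and mentioned the alternative of complexifying $L$. We follow this alternative. The points of contact are prescribed here, and in return there is no correction term, so that the invariant directly bounds the number of solutions.

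The quantum index and the sign are due to Mikhalkin \cite{Mik}, for the boundary of a toric surface. He proved the invariance of the corresponding count and computed it tropically for real points. Blomme \cite{Blo} treated non-real points. The shift by the angles $\theta_j$ appears in his work, and his tropical formula contains a toric analogue of the first identity of Theorem \ref{theorel}. Itenberg and Shustin formulated the toric problem in terms of curves inscribed in a quadrant \cite{IS1}. In \cite{IS2}, they define a quantum index for del Pezzo surfaces with a smooth anticanonical curve and point out that it can serve to define refined invariants. To our knowledge, no such count had been evaluated, or shown to be non-zero, for a smooth $D$. Other signed counts of contact curves, obtained from double covers, can be found in \cite{FK}. Our proofs use no tropical geometry. Both identities of Theorem \ref{theorel} come from moving one point $\zeta_j$ once around $D$.

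\subsection{The case of plane cubics}

Let $D\subset\C P^2$ be a smooth real cubic with oval $L$, and let $\beta$ be $d$ times the class of a line. Inscribed curves then have degree $2d$. The invariant $GW_\beta$ is the number $N_d=1,1,12,620,87304,\dots$ of complex rational curves of degree $d$ through $3d-1$ generic points.

\begin{prop}\label{propplane}
Let $r+s=3d$ with $r\geq2$, and let $\underline\zeta\in\P_I^*$ be generic. Consider the real rational curves of degree $2d$ whose real branch lies in $B$, which are tangent to $L$ at the $r$ real points $\zeta_j$ and pass through the $s$ other ones. Such curves exist, and their number is at least
$$2^{s-1}\,\frac{(r-2)!}{(2d)^{2r-4}}\,N_d.$$
\end{prop}

For $r=2$, this bound is $2^{3d-3}N_d$. In general, since $\log N_d=3d\log d+O(d)$ by \cite{DFI}, it is at least $c^d d^{\,s}$ for an absolute constant $c>0$.

The moduli space of inscribed curves is studied in \S\ref{sectmoduli}. The two theorems are proved in \S\ref{sectproofs}. In \S\ref{sectplane}, we prove Proposition \ref{propplane} and say what remains open.

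\section{Moduli space of real rational curves inscribed in $B$}\label{sectmoduli}

Set $N=r+2s-1$. In this section $n$ may be smaller than three, provided that $N\geq1$. The map $\ev$ takes values in the oriented $N$-dimensional manifold
$$\widehat\P_I=\Big\{\underline\zeta\in L^r\times D^s\ \Big|\ 2\sum x_j=2\re\zeta(\beta)\Big\},$$
in which $\P_I$ is open. The space $\M_I$ and the map $\ev$ are semialgebraic.

We use two standard properties of the space of genus zero stable maps with $N+1$ marked points, in a fixed class of anticanonical degree $2n$. It is compact \cite{FP}, and its dimension at every point is at least the expected one, $2n+N$ (see \cite{Kol}, II.1.7). The condition on $u^*D$ is locally given by $2n$ equations. The locus it defines therefore has dimension at least $N$, also at nodal curves. Consequently:

\medskip
$(*)$ {\it At a real map without automorphisms where its Zariski tangent space has dimension at most $N$, this locus is smooth and its real part is a manifold of dimension $N$.}

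\subsection{Normal sheaf}

The arguments of this paragraph are logarithmic versions of the usual ones for Severi varieties, see \cite{CH}. Let $u\in\M_I$ and let $Z$ be the set of the $N+1$ points $z_j$, $\overline z_j$. The form $\Omega$ trivializes the determinant of $T=T_X(-\log D)$. The differential $du$ is a morphism $T_{\C P^1}(-Z)\to u^*T$ which does not vanish on $Z$. Denote by $E(u)$ its divisor of zeros and by $c(u)$ the degree of $E(u)$. We call $u$ {\it regular} when $c(u)=0$, that is, when it is an immersion outside $Z$.

To a first order deformation $\delta=(\delta u,\delta z_j)$ of $u$ in $\M_I$, we associate the rational $1$-form
$$\alpha_\delta=\Omega(\delta u,du).$$
Let $V_u$ be the space of real $1$-forms with at most simple poles, all in $Z$. Its dimension is $N$.

\begin{lemma}\label{lemalpha}
1) The form $\alpha_\delta$ belongs to $V_u$ and vanishes on $E(u)$. Its residue at $z_j$ is $2\delta\zeta_j$ if $j\in I$, and $\delta\zeta_j$ otherwise. The residues thus identify $d\ev$ with $\delta\mapsto\alpha_\delta$.

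2) If $\alpha_\delta=0$, then $\delta u=du(v)$ for a rational vector field $v$ whose poles are bounded by $E(u)$. If $v$ has no pole, then $\delta$ is trivial.
\end{lemma}
\pf
Let $k\in\{1,2\}$ be the vanishing order of $g\circ u$ at $z_j$. In a coordinate $t$ near $z_j$,
$$\alpha_\delta=h\,(\delta\zeta\;d\log g-\delta\log g\;d\zeta),\qquad \delta\log g=-\frac{k\,\delta z_j}{t-z_j}+O(1).$$
The pole is simple, with residue $k(\delta\zeta(z_j)+\zeta'(z_j)\delta z_j)=k\,\delta\zeta_j$. Outside $Z$, the form is holomorphic and vanishes with $du$. This proves 1).

If $\alpha_\delta=0$, then $\delta u$ is proportional to $du$, which defines $v$. Outside $Z$, its poles are bounded by $E(u)$. The second formula above shows that $v$ is regular at $z_j$, with value $-\delta z_j$. When $v$ has no pole, $\delta$ is therefore a reparameterization. \fin

\begin{lemma}\label{lemgeneric}
1) The curves which are not regular have an image under $\ev$ of positive codimension.

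2) If $N\geq2$, the same holds for the curves which are not immersions, and the curves with $c(u)\geq2$ have an image of codimension at least two.
\end{lemma}
\pf
Stratify these sets into manifolds. It suffices to bound the rank of $d\ev$ on each stratum. The forms of $V_u$ which vanish on $E(u)$ make up a space of dimension $\max(N-c(u),0)$. This settles the claims about $c(u)$.

A regular curve can only fail to be an immersion at a real point $z_j$. On a stratum where this happens, choose $t$ so that $z_j=0$. Then $\zeta\circ u=\zeta_j+O(t^2)$ and $\alpha_\delta=h\,\delta\zeta_j\,d\log g+O(t)dt$. So $\alpha_\delta$ vanishes at $z_j$ whenever its residue there is zero. But for $N\geq2$, the space $V_u$ contains a form with exactly two poles, both different from $z_j$, and such a form has no zero. Hence $d\ev$ is not onto. \fin

\subsection{Critical points of $\ev$ and orientation}

We first extend $\sigma$ to all regular curves. The real part of $T$ is an oriented plane bundle over $B$, hence it is trivial. Let $\rho(u)$ be the algebraic number of half turns made in it by the line $du(T\R P^1)$. This is a locally constant function of the regular curve $u$.

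If $u$ is an immersion, then near a point of contact it is modelled on $(x,g)=(\epsilon_jt,t^2)$. Its velocity is $(\epsilon_j,2t)$ in the frame $(\partial_x,\partial_g)$, and $(\epsilon_j,2/t)$ in the frame $(\partial_x,g\partial_g)$ of $T$. The first line passes through the horizontal position and the second through the vertical one. It follows that $\rho=2w-\sum\epsilon_j$, so that
\begin{equation}\label{eqsign}
\sigma(u)=(-1)^{(\rho(u)+r)/2-1}.
\end{equation}
We take (\ref{eqsign}) as the definition of $\sigma$ on regular curves.

\begin{prop}\label{proporient}
Assume that $N\geq2$. The open set $\M_I'=\{c\leq1\}$ is a manifold of dimension $N$, and $\ev$ is a local diffeomorphism at regular curves. Moreover, $\M'_I$ has an orientation for which the local degree of $\ev$ at each regular curve $u$ is $\sigma(u)$.
\end{prop}
\pf
At a regular curve, $d\ev$ is injective by Lemma \ref{lemalpha}, and $(*)$ applies.

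Let now $c(u_0)=1$. The point $t_0=E(u_0)$ is real and is mapped to the interior of $B$. Choose real coordinates $(a,b)$ near $u_0(t_0)$ such that $t_0$ is a non-degenerate critical point of $a\circ u_0$. For $u$ close to $u_0$, let $\tau(u)$ be the nearby critical point of $a\circ u$. Set
$$\gamma(u)=(b\circ u)'(\tau(u)),\qquad \lambda(\delta)=\delta(a\circ u)(\tau(u)).$$
Up to a non-vanishing factor, the value of $\alpha_\delta$ at $\tau(u)$ is $\gamma(u)\lambda(\delta)$. Complete the evaluation at $\tau(u)$ to a basis of $V_u^*$ by functionals $l_2,\dots,l_N$ depending continuously on $u$.

We claim that $\delta\mapsto(\lambda(\delta),l_2(\alpha_\delta),\dots,l_N(\alpha_\delta))$ is injective at $u_0$. Indeed, an element of its kernel has $\alpha_\delta=0$, so that $\delta u=du(v)$ with at most a simple pole of $v$ at $t_0$. Then $\lambda(\delta)$ is the residue of $v$ times $(a\circ u_0)''(t_0)$, so $v$ has no pole and $\delta=0$.

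By $(*)$, $\M_I$ is smooth at $u_0$. Near $u_0$, the Jacobian of $\ev$ is $\gamma$ times a non-vanishing function. On the other hand, when $\gamma(u)\neq0$, the velocity of $u$ makes almost a half turn near $\tau(u)$, in a direction given by the sign of $\gamma(u)$. The two cases differ by $2$ in $\rho$, so $\sigma\cdot\sgn\gamma$ is constant near $u_0$. The orientation defined by $\sigma$ and $\ev$ on regular curves thus extends over $u_0$. \fin

\subsection{Variation of the area}

\begin{lemma}\label{lemarea}
Along any smooth family in $\M_I$, one has $d{\cal A}=-2\pi\sum_{j\notin I}d\theta_j$.
\end{lemma}
\pf
On $B\setminus L$, the form $\Omega$ has a primitive $\eta$ which, in a collar of $L$, is the sum of $-\log g\,dx$ and of a form smooth up to $L$. By Stokes' formula, ${\cal A}(u)=\int_{\R P^1}u^*\eta$. Reparameterize the family so that the real points $z_j$ are fixed, differentiate, and integrate by parts. The boundary terms on the two sides of each real point $z_j$ cancel. Thus $\delta{\cal A}$ is the principal value of $\int_{\R P^1}\alpha_\delta$. By the residue theorem and Lemma \ref{lemalpha}, it equals $\pi i\sum_{j\notin I}(\delta\zeta_j-\delta\overline\zeta_j)$. \fin

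\begin{cor}\label{cordegree}
Assume that $N\geq2$. Let $U\subset\P_I$ be a connected open set with continuous real determinations of the $\theta_j$, and use these to define $\kappa$. Let $\M^\flat$ be an open and closed subset of $\ev^{-1}(U)$ which is proper over $U$. Then the sum of $\sigma(u)q^{\kappa(u)}$ over $\M^\flat\cap\ev^{-1}(\underline\zeta)$ does not depend on the generic point $\underline\zeta\in U$.
\end{cor}
\pf
By Lemma \ref{lemarea}, $\kappa$ is locally constant on $\M^\flat$. The image of $\M^\flat\cap\{c\geq2\}$ is closed and has codimension at least two, so its complement in $U$ is connected. Over this complement, each coefficient of the sum is the degree of a proper map between oriented manifolds, by Proposition \ref{proporient}. \fin

\subsection{Gromov compactification}

The limits of curves of $\M_I$ have subcurves in finitely many homology classes. We call {\it wall} a hypersurface of $\X$ with equation $2\sum_{j\in J}x_j=\zeta(\beta')$, where $\beta'$ is one of these classes and $J$ is a non-empty proper subset of $\{1,\dots,n\}$. The components of the complement of the walls are the {\it chambers}.

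\begin{lemma}\label{lemcompact}
Let $r\geq1$, and let $u_k\in\M_I$ converge to a stable map $u_\infty$, with $\ev(u_k)\to\underline\zeta\in\P_I$.

1) If $\underline x$ lies in a chamber, then one of the following holds.

a) The map $u_\infty$ has only one non-constant component, and it is an inscribed curve of some type $I'\supset I$. For $j\in I'\setminus I$, one has $\theta_j=0$, and the points $z_j$, $\overline z_j$ of $u_k$ merge.

b) One has $I=\{j_0\}$ and $\sum\zeta_j=\zeta(\beta)$. The map $u_\infty$ consists of an irreducible rational curve $C$ of class $\beta$ through $\zeta_1,\dots,\zeta_n$ and of its conjugate, joined by a constant component mapped to $\zeta_{j_0}$.

2) Let $r\geq2$, let $\underline x$ be a generic point of a wall given by $J$, and let the $\theta_j$, $j\notin I$, be generic. Then either $u_\infty\in\M_I$, or $u_\infty$ consists of two inscribed curves, carrying the indices in $J$ and those outside $J$. These are glued at a real point mapped to the interior of $B$.
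\end{lemma}
\pf
The domain $\Sigma$ of $u_\infty$ is a real nodal curve of genus zero. Its real part is non-empty and connected, separates each non-real $z_j$ from $\overline z_j$, and is mapped to $B$. No non-constant component is mapped into $D$, and each of them meets $D$ by (H2).

Let $K$ be a connected component of $u_\infty^{-1}(D)$. Apply the argument principle to $g\circ u_k$ in a neighbourhood of $K$. It shows that the non-constant branches which meet $K$ have a total intersection number with $D$ equal to the number of marked points in $K$, real ones being counted twice. As the $x_j$ are distinct, these marked points all have the same index $j$. If the total is one, then $K$ is a smooth point of $\Sigma$ by stability. If it is two, then $K$ meets $\R\Sigma$, so that $\theta_j=0$, and there are three cases.

-- There is one branch, with a contact of order two. By stability, $K$ is a smooth point if $j\in I$. Otherwise, it is one constant component carrying $z_j$ and $\overline z_j$.

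-- There are two real branches transversal to $D$. They leave $B$, so this does not occur.

-- There are two conjugate branches transversal to $D$. Then $\R\Sigma\subset K$, hence $I=\{j\}$.

Thus each index belongs to exactly one orbit of non-constant components under conjugation, and each orbit carries some index. If there are several orbits, Abel's theorem applied to each of them puts $\underline x$ on a wall.

In case 1), there is only one orbit. It is a real component, which gives a), or a pair of conjugate ones, which gives b). Stability leaves no other constant component.

In case 2), a non-real component would give, again by Abel's theorem, a non-trivial relation among the $\theta_j$. So all the non-constant components are real. There are at most two of them, since $\underline x$ is a generic point of its wall. Since $\theta_j\neq0$ for $j\notin I$, every $K$ is a smooth point, and there is no constant component. \fin

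In particular, for $r\geq1$, a generic fibre of $\ev$ over $\P^*_I$ is compact and made of regular curves. It is therefore finite.

\section{Proofs of Theorems \ref{theoinv} and \ref{theorel}}\label{sectproofs}

From now on $n\geq3$, so that $N\geq2$. The next three propositions follow the same pattern. Over a given point $\underline\zeta$, Lemma \ref{lemcompact} leaves finitely many degenerate limits, and we describe the curves of $\M_I$ close to them. Over a small neighbourhood $U$ of $\underline\zeta$, the {\it remaining curves} form an open and closed subset of $\ev^{-1}(U)$ which is proper over $U$. Corollary \ref{cordegree} applies to them.

\subsection{Neighbourhood of reducible curves}

\begin{prop}\label{propred}
Let $r=2$, and consider a wall given by a set $J$ disjoint from $I$. Near a generic point of $\P_I^*$ above this wall, $\Gamma_I$ takes the same value on both sides.
\end{prop}
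\pf
Let $u_1$, $u_2$ be the components of a limit given by Lemma \ref{lemcompact}, with $u_1$ carrying $J$. Each of them has at least two marked points, so \S\ref{sectmoduli} applies to it. The part of $\P_I^*$ above the wall is locally the product of the two corresponding spaces $\widehat\P$. By Lemma \ref{lemgeneric}, $u_1$ and $u_2$ are regular. They are therefore isolated, and there are finitely many such pairs.

Their real branches are transversal. Indeed, along a family of pairs which remain tangent, the two normal displacements at the point of tangency agree. So if the form $\alpha$ of $u_2$ is zero, that of $u_1$ vanishes at this point. As the forms of $V_{u_1}$ have no common zero, such a family does not dominate the product.

Fix the pair and an intersection point of the parameterized real branches, and glue $u_1$ to $u_2$ there. Near the node, the neighbouring real maps are embeddings with image $ab=\varepsilon$, in suitable real coordinates $(a,b)$. We choose these so that $u_1$ and $u_2$ run along the $a$-axis and the $b$-axis in the positive direction. Write $\Omega=\omega\,da\wedge db$. The sign of $\omega(0)$ is the local intersection index of the two real branches.

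For a first order deformation $\delta$ of the nodal map, the form $\alpha_\delta$ on the first component has an additional pole $-\omega(0)\,\delta\varepsilon\,da/a$ at the node. The residue theorem gives
\begin{equation}\label{eqside}
2\sum_{j\in J}\delta x_j=\omega(0)\,\delta\varepsilon .
\end{equation}
If $d\ev(\delta)=0$, then $\delta\varepsilon=0$, and $\delta$ is trivial by Lemma \ref{lemalpha} and transversality. By $(*)$, $\ev$ is a local diffeomorphism at the nodal map, and it sends $\{\varepsilon=0\}$ onto the wall.

The smoothing which respects the two orientations, and so glues the two upper half planes, is $\varepsilon<0$. By (\ref{eqside}), our intersection point gives exactly one inscribed curve on one side of the wall and none on the other. The side is determined by the sign of $\omega(0)$.

For this curve, $\rho=\rho(u_1)+\rho(u_2)$ and $\kappa=\kappa(u_1)+\kappa(u_2)$. Its contribution to $\Gamma_I$ thus does not depend on the chosen intersection point. Now two closed curves in a disk have as many positive as negative intersection points. Hence each pair $(u_1,u_2)$ contributes equally to the two sides, and so do the remaining curves. \fin

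\subsection{Neighbourhood of the case $\zeta_j\in L$}

Let $r\geq1$, $j\notin I$ and $I'=I\cup\{j\}$. A generic point $\underline\zeta\in\P^*_{I'}$ is also a point of $\P_I$, with $\theta_j=0$. Denote by $\Gamma_I^0$ and $\Gamma_I^{2\pi}$ the values of $\Gamma_I$ at neighbouring generic points of $\P_I^*$ where $\theta_j$ is close to $0$ and to $2\pi$ respectively.

\begin{prop}\label{proprot}
One has $q^{1/2}\,\Gamma_I^0-q^{-1/2}\,\Gamma_I^{2\pi}=\Gamma_{I'}(\underline\zeta)$.
\end{prop}
\pf
By Lemma \ref{lemcompact}, the degenerate limits over $\underline\zeta$ are the curves $u_0\in\M_{I'}$. They are immersions by Lemma \ref{lemgeneric}. Choose $t$ so that $z_j=0$ for $u_0$. Then $(\zeta\circ u_0)'(0)$ is non-zero, and its sign is $\epsilon_j(u_0)$.

Consider the real maps close to $u_0$ for which the term $2z_j$ of $u^*D$ is replaced by the zeros of $(t-t_0)^2+e$, with $t_0$ and $e$ real. Counting equations as in \S\ref{sectmoduli}, this space has dimension at least $N$. Its hypersurface $\{e=0\}$ is $\M_{I'}$, whose tangent space has dimension $N-1$. It is therefore smooth of dimension $N$, with $de\neq0$. Let $x_j$ be the mean of the values of $\zeta$ at the two zeros. Then $e$ and the coordinates of $\P_{I'}$ are local coordinates on this space.

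The inscribed curves of type $I$ near $u_0$ are those with $e>0$. For them, $z_j=t_0+i\sqrt e$, and modulo $2\pi$ the angle $\theta_j$ is an analytic function of $\sqrt e$ with
$$\theta_j=(\zeta\circ u_0)'(0)\,\sqrt e\,(1+o(1)).$$
So $u_0$ gives one curve $u$ to $\Gamma_I^0$ if $\epsilon_j(u_0)=+1$, one curve $u$ to $\Gamma_I^{2\pi}$ if $\epsilon_j(u_0)=-1$, and no other.

The Whitney index and the area $\int u^*\eta$ are continuous as $e\to0$. Hence $\sigma(u)=\epsilon_j(u_0)\sigma(u_0)$ and $\kappa(u)=\kappa(u_0)-\epsilon_j(u_0)/2$. Write $\Gamma_{I'}(\underline\zeta)=R^++R^-$ according to the sign of $\epsilon_j$. Let $R$ be the contribution of the remaining curves, computed with the determination of $\theta_j$ close to $0$. Adding $2\pi$ to $\theta_j$ multiplies it by $q$. Therefore
$$\Gamma_I^0=R+q^{-1/2}R^+,\qquad \Gamma_I^{2\pi}=qR-q^{1/2}R^-,$$
and the result follows. \fin

\subsection{Neighbourhood of pairs of complex conjugate curves}

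Let $I=\{1\}$, so that $\zeta_2,\dots,\zeta_n$ are coordinates on $\P_I$. Set $\zeta_0=\zeta(\beta)-\sum_{j\geq2}\zeta_j$ and $S=\{\im\zeta_0=0\}\subset\P_I^*$. Along $S$, one has $\zeta_0=\zeta_1$.

\begin{prop}\label{propsphere}
Near a generic point of $S$, the value of $\Gamma_I$ at $q=1$ is larger by $GW_\beta$ on the side $\im\zeta_0>0$ than on the side $\im\zeta_0<0$.
\end{prop}
\pf
We first count the degenerate limits. By Abel's theorem, a complex stable map of genus zero and class $\beta$ through $\zeta_2,\dots,\zeta_n$ cuts out $\zeta_1+\dots+\zeta_n$ on $D$. As $\underline x$ lies on no wall, (H2) shows that it is an irreducible curve $C$, transversal to $D$. The proof of Lemma \ref{lemgeneric} holds over $\C$, and the real hypersurface $S$ is Zariski dense in $D^{n-1}$. Hence $C$ is immersed. Its normal bundle has degree $n-2$, so it becomes ${\cal O}(-1)$ once twisted by the $n-1$ point conditions. Each $C$ thus counts for one in $GW_\beta$, and there are exactly $GW_\beta$ such curves.

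Near $\zeta_1$, the curve $C$ and its deformations through neighbouring points $\zeta_2,\dots,\zeta_n$ have equations $\zeta=\zeta_0+\mu g+O(g^2)$. At a generic point of $S$, the slope $\mu$ is not real. Otherwise, when $\zeta_0$ is kept fixed, $\mu$ would be a real-valued holomorphic function, hence constant. The corresponding forms $\alpha$ would all vanish at $z_1$. This is false for the form whose only poles are $z_2$ and $z_3$.

So $C$ and $\overline C$ are transversal at $\zeta_1$. Gluing them there gives a real immersion of a nodal curve. Its normal bundle, twisted by the $2n-2$ point conditions, is trivial on each component. Its real deformations therefore form a manifold with coordinates $(\zeta_2,\dots,\zeta_n,\varepsilon)$, where the node of the domain is smoothed as $tt'=\varepsilon$, with real structure $(t,t')\mapsto(\overline{t'},\overline t)$. The curves of $\M_I$ close to our limit are among these deformations.

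For $\varepsilon=0$, the node is mapped to the real point $y$ of the deformed curve $C$ near $\zeta_1$. It satisfies
$$g(y)=-\frac{\im\zeta_0}{\im\mu}\,(1+o(1)).$$
For $\varepsilon<0$, the domain has no real point. For $\varepsilon>0$, its real part is the circle $t=\overline{t'}=\sqrt\varepsilon\,e^{i\varphi}$. Take $t=g-g(y)$ on $C$. In the coordinates $(x,g)$, the image of this circle is then
$$y+2\sqrt\varepsilon\,\re\big(e^{i\varphi}v\big)+O(\varepsilon),\qquad v=(\mu,1)+o(1),$$
and it depends analytically on $(\sqrt\varepsilon,\varphi)$. It is a small strictly convex oval. The minimum of $g$ on it is $g(y)-2\sqrt\varepsilon\,(1+o(1))$, a strictly decreasing function of $\sqrt\varepsilon$. So if $g(y)>0$, exactly one value of $\varepsilon$ gives an oval contained in $B$ and tangent to $L$, and otherwise none does. By Abel's theorem, the point of contact is the prescribed one.

The half of the domain in the class $\beta$ is $|t|>\sqrt\varepsilon$, so its boundary runs clockwise in $t$. The map $t\mapsto(\re\mu t,\re t)$ has determinant $\im\mu$. Hence $w=\epsilon_1=-\sgn\im\mu$ and $\sigma=-\sgn\im\mu$. The condition $g(y)>0$ now reads $\sgn\im\zeta_0=\sigma$.

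Thus each $C$ gives either one positive curve on the side $\im\zeta_0>0$, or one negative curve on the side $\im\zeta_0<0$. In both cases it adds $1$ to the difference, to which the remaining curves add nothing. \fin

\subsection{Proofs of Theorems \ref{theoinv} and \ref{theorel}}

\subsubsection{Proof of Theorem \ref{theoinv}}

Fix a chamber and let $r\geq2$. By Lemma \ref{lemcompact}, $\ev$ is proper over the product of this chamber with $]0,2\pi[^s$. By Corollary \ref{cordegree}, $\Gamma_I$ is constant at generic points of this product. Proposition \ref{proprot} then gives $\Gamma_{I\cup\{j\}}=(q^{1/2}-q^{-1/2})\Gamma_I$, so that
\begin{equation}\label{eqall}
\Gamma_{\{1,\dots,n\}}=(q^{1/2}-q^{-1/2})^{n-r}\,\Gamma_I.
\end{equation}
Since $\Z[q^\R]$ is a domain, it remains to prove that the left hand side does not depend on the chamber.

Consider a wall given by $J$. As $n\geq3$, we may assume that at least two indices lie outside $J$, after replacing $J$ with its complement if necessary. Let $I$ consist of two of them. By Proposition \ref{propred} and (\ref{eqall}), $\Gamma_{\{1,\dots,n\}}$ does not change across this wall. It is thus constant on each component of $\X$.

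It is also invariant under permutations of the points, and the quotient of $\X$ by permutations is connected. Indeed, fix a real lift of $\re\zeta(\beta)$. An unordered configuration has a unique lift $x_1<\dots<x_n<x_1+\ell$ with this sum, and these lifts form a convex set. $\square$

\subsubsection{Proof of Theorem \ref{theorel}}

The first identity follows from (\ref{eqall}). For the second one, take $I=\{1\}$. Fix generic values of $\underline x$ and $\theta_3,\dots,\theta_n$, and let $\theta_2$ increase from $0$ to $2\pi$. By Lemma \ref{lemcompact} and Corollary \ref{cordegree}, $\Gamma_I$ can only change when this segment crosses $S$. It does so exactly once, at a generic point of $S$, with $\im\zeta_0$ decreasing. By Proposition \ref{propsphere}, the value of $\Gamma_I^0-\Gamma_I^{2\pi}$ at $q=1$ is $GW_\beta$. By Proposition \ref{proprot}, this value is also $\Gamma^\beta_2(1)$. $\square$

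\section{On real rational curves inscribed in the oval of a cubic}\label{sectplane}

\subsection{Proof of Proposition \ref{propplane}}

An inscribed curve over $\P^*_I$ with $\theta_j\neq\pi$ for all $j$ is birational onto its image. If $s>0$, this is because a non-real $\zeta_j$ has only one preimage, which is simple. If $s=0$, a multiple cover would have degree two and $3d\geq3$ ramification points, which is impossible.

\begin{lemma}\label{lemspread}
In the plane, any two exponents of $\Gamma_2^\beta(q)$ differ by an integer of absolute value at most $4d^2$.
\end{lemma}
\pf
Let $u$, $u'$ be two curves over the same generic point, with $r=2$. Push their real branches off $L$ by adding a small positive constant to $g$ near the two real marked points, with a cut-off. Each half now meets $D$ transversally in $3d$ points, at or near the $\zeta_j$. Close up the two halves by $2$-chains in the interior of $B$ and take the difference of these cycles. Remove small disks around the points of $D$, and join their boundaries in pairs by short tubes. We obtain a cycle $Y$ of $\C P^2\setminus D$. As $\Omega$ vanishes on holomorphic curves, $\int_Y\Omega$ tends to $\pm({\cal A}(u)-{\cal A}(u'))$ when the perturbations tend to zero.

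By the Gysin sequence, $Y$ is homologous to the tube over some cycle $a\ell+2\pi ib$ of $D$, with $a,b\in\Z$. Hence $\re\int_Y\Omega=\pm4\pi^2b$ and $Y\cdot B=\pm b$. It follows that $|\kappa(u)-\kappa(u')|=|Y\cdot B|$.

To bound $Y\cdot B$, work in an affine chart containing $B$. Push a large subdisk of $B$ slightly in a constant imaginary direction, so that it avoids the two chains. There are three kinds of contributions.

-- A point of $\mathbb H$ mapped to $B$ is an intersection of a branch of the curve with its conjugate. Its local index is bounded in absolute value by their intersection multiplicity. By the genus formula, these points give at most $(2d-1)(d-1)$ for each curve.

-- The boundary gives, up to sign, the Whitney index. This is at most $2d-1$ in absolute value, since the dual curve has degree at most $4d-2$.

-- The two tubes near $L$ give at most $1$ each.

Altogether, $|Y\cdot B|\leq 2d(2d-1)+2\leq4d^2$. \fin

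\noindent{\bf Proof of Proposition \ref{propplane}:}

Existence follows from Corollary \ref{corexist}. Let $\Vert\Gamma^\beta_r\Vert$ be the sum of the absolute values of the coefficients of $\Gamma^\beta_r$. By Theorem \ref{theorel} and Lemma \ref{lemspread}, its exponents lie within $4d^2$ of some real number $k_0$. By Theorem \ref{theorel} again, the derivative of order $r-2$ of $h\mapsto e^{-k_0h}\Gamma_r^\beta(e^h)$ at $h=0$ is $(r-2)!\,N_d$. Hence
$$(r-2)!\,N_d\leq(4d^2)^{r-2}\,\Vert\Gamma^\beta_r\Vert.$$
There are $2^s$ ways to choose one point in each pair $\{\zeta_j,\overline\zeta_j\}$, $j\notin I$. Each choice is a generic point of $\P_I^*$, over which lie at least $\Vert\Gamma^\beta_r\Vert$ inscribed curves. A real curve accounts for two inscribed curves in all, one for each orientation. The number of real curves is thus at least $2^{s-1}\Vert\Gamma^\beta_r\Vert$. $\square$

\subsection{Final remarks}

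1) For $d=1$ and $r=3$, the three points of contact determine the conic. Its two orientations give $\Gamma_3^\beta=q^\kappa-q^{-\kappa}$, and Theorem \ref{theorel} forces $\kappa=1/2$. So $\Gamma_2^\beta=1$, and all these tritangent conics enclose the same $\Omega$-area $2\pi^2$.

2) The hypothesis $r\geq2$ cannot be dropped. By Proposition \ref{propsphere}, the count with one tangency is not invariant whenever $GW_\beta\neq0$.

3) We have reduced all the invariants $\Gamma_r^\beta$ to $\Gamma_2^\beta$, but we have computed the latter only at $q=1$. In view of \cite{Mik}, we expect that in the plane it is the genus zero Block--G\"ottsche polynomial of degree $d$ \cite{BG}. Its value at $q=-1$ would then be Welschinger's invariant $W_d$, and there would be at least $2^{3d-3}W_d$ real curves when all the tangencies are real. We have not proved this.

4) We have not studied how $\Gamma_2^\beta(q)$ varies with the pair $(X,D)$. Our arguments use the form $\Omega$, and they do not cover the non-integrable almost complex structures allowed in \cite{W2}.

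\end{document}
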